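\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\Le}{\mathscr L_\epsilon}
\newcommand{\Q}{\mathfrak L_\epsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Metastability beyond Gibbs measures]{Metastability and time scales for parabolic equations with drift: beyond Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

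\begin{abstract}
Let $u_\e$ solve $\partial_tu=b\cdot\nabla u+\e\Delta u$ on $\R^d$ with a bounded continuous initial datum. Landim, Lee and Seo computed the limit of $u_\e$ on every time scale when the underlying diffusion has a Gibbs invariant measure with a Morse potential and the orbits leaving a saddle end at local minima. We study the problem without these assumptions.

For every confining drift with finitely many stable equilibria whose basins have dense union, $u_\e$ is approximated uniformly in time by a finite Markov chain, and the full multi-scale description holds along subsequences. Subsequences cannot be avoided: for some Gibbs drift with a Morse potential, $u_\e$ oscillates periodically in $\log(1/\e)$.

When each optimal transition goes through a single saddle, we prove an Eyring--Kramers formula for the rates of the chain. It needs neither a Gibbs measure nor regularity of the quasi-potential at the saddle, and it contains the formula predicted by Bouchet and Reygner. It gives convergence without subsequences if the optimal paths are non-degenerate or the drift is real-analytic.
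\end{abstract}
\maketitle

\section{Introduction}

Let $b$ be a smooth vector field on $\R^d$ and let $u_0$ be bounded and continuous. We study, as $\e\to0$, the bounded solution of
\begin{equation}\label{pde}
\partial_tu_\e=\Le u_\e,\qquad u_\e(0,\cdot)=u_0,\qquad \Le=b\cdot\nabla+\e\Delta .
\end{equation}
It is given by $u_\e(t,x)=\EE_x[u_0(x_\e(t))]$, where $dx_\e=b(x_\e)\,dt+\sqrt{2\e}\,dB_t$. We write $\alpha_\e\prec\beta_\e$ if $\alpha_\e/\beta_\e\to0$, and $\alpha_\e\sim\beta_\e$ if $\alpha_\e/\beta_\e\to1$.

\subsection{Multi-scale structure of the solution}
Landim, Lee and Seo \cite{LLS1,LLS2} found time scales $\theta^{(1)}_\e\prec\dots\prec\theta^{(\mathfrak q)}_\e$ with the following property. On each of them $u_\e$ converges to the semigroup of a finite Markov chain, and between two of them its limit is constant in time. Their theorem has three structural hypotheses.
\begin{itemize}
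\item[(i)] $b=-(\nabla U+\ell)$ with $\ell\cdot\nabla U=0$ and $\dv\ell=0$, so that $e^{-U/\e}dx$ is invariant.
\item[(ii)] $U$ is a Morse function.
\item[(iii)] Both orbits leaving a saddle of index one end at local minima.
\end{itemize}
As explained in \cite{LLS1}, their method depends on (i) and (iii) in an essential way. We prove the following.
\begin{itemize}
\item Along subsequences the whole description survives without (i), (ii) and (iii) (Theorems \ref{t:red} and \ref{t:hier}).
\item Along the full family $\e\to0$ it can fail when only (iii) is dropped (Theorem \ref{t:cex}).
\item Along the full family it holds without (i), with explicit constants, under a version of (iii) for the optimal transitions and a non-degeneracy condition. For real-analytic drifts the limits exist without the latter (Corollary \ref{c:full}).
\end{itemize}

\subsection{Connection to the Eyring--Kramers formula}
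At a critical time scale the limit depends on the prefactors of the transition rates. Without (i), Bouchet and Reygner \cite{BR} predicted these by a formal computation, assuming that the quasi-potential is smooth up to the saddle. Maier and Stein \cite{MS2} had observed that this smoothness often fails. Theorem \ref{t:EK} proves the prediction and also gives the prefactor in the non-smooth case.

The proof never describes the invariant density near the saddle. It uses that density near the stable equilibrium, where it has a regular expansion. Along the rest of the optimal path it uses the committor, the probability of reaching the target first. The phase of the committor is the cost of reaching the target. This function is always the square of a smooth function on the near side of the saddle. Green's formula matches the two expansions on a small surface around the stable equilibrium.

\subsection{Related works}
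Logarithmic asymptotics for general drifts, and the graph formulas used below, are due to Freidlin and Wentzell \cite{FW}. Sharp rates were obtained in \cite{BEGK} for gradient drifts and in \cite{LM,LS,BLM} for Gibbs measures. The closest rigorous result without a Gibbs measure that we know is that of Le Peutrec, Michel and Nectoux \cite{LMN}. They assume $b=-(\nabla U+\ell)$ with $\ell\cdot\nabla U=0$, treat the exit through a boundary on which $b$ does not vanish, and leave the saddle case open. Expansions of the invariant density for a single attractor go back to \cite{Sheu,Day,Mik}.

Berglund \cite{Ber} approximates, uniformly in time, the trace of a metastable discrete-time chain near its stable points by a finite chain. His rates are identified up to logarithmic equivalence. Hierarchies for finite chains and semi-Markov processes whose rates are assumed comparable are built in \cite{LX,FK,KI}.

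We borrow several ideas. The use of resolvents follows \cite{LMS}, and recording visits at a finite rate follows \cite{BGM}. The Gaussian profile with corrected argument comes from \cite{LM,BLM}. Lemma \ref{l:semi} is an asymptotic form of an argument of Doob \cite{Doob}, and the exchange of arrows between forests appears in \cite{Bus}. The counterexample uses the Gaussian exit from an unstable equilibrium, as in \cite{Bak}.

\subsection{Novelty and limits of the article}
To our knowledge, Theorem \ref{t:EK} is the first proof of an Eyring--Kramers formula across a saddle for non-Gibbs diffusions in arbitrary dimension. Theorems \ref{t:red} and \ref{t:hier} cover critical time scales with no assumption on the rates.

We do not obtain sharp rates for a non-Gibbs drift whose optimal paths break at further equilibria, and we do not claim that our condition (S) below is generic. Formal computations \cite{MS1} indicate non-universal powers of $\e$ in that regime. We take $b$ of class $C^\infty$, whereas \cite{LLS2} needs only $C^2$.

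\section{Main results}

\subsection{Drift and zero-noise dynamics}
Let $\D(m)$ be the domain of attraction of $m$ for $\dot x=b(x)$. We always assume:
\begin{itemize}
\item[(A1)] There are a $C^2$ function $\Phi\ge0$ tending to infinity and a compact set $K_0$ such that $\Le\Phi+|\nabla\Phi|^2\le-1$ outside $K_0$ for all small $\e\ge0$.
\item[(A2)] There is a finite set $\M_0$ of asymptotically stable equilibria such that $\bigcup_{m\in\M_0}\D(m)$ is dense. We suppose $n=|\M_0|\ge2$.
\end{itemize}
Degenerate equilibria and unstable cycles are allowed. The sharp results use a condition which implies (A2), with $\M_0$ the set of sinks:
\begin{itemize}
\item[(A3)] $b$ has finitely many zeros, all hyperbolic, and every forward orbit converges.
\end{itemize}
Fix $\delta_0>0$ so that the closed balls $\E(m)=\overline B(m,\delta_0)$ lie in $\D(m)$.

\subsection{The reduced chain}
Let $\B_m=B(m,\e^2)$, let $\chi_m$ be its indicator, and put $\chi=\sum_m\chi_m$. Take an independent Poisson clock of rate one. A ring that occurs while $x_\e\in\B_m$ is called a \emph{mark of type $m$}. Let $\zeta$ be the time of the first mark, $h_m(x)$ the $\PP_x$-probability that it has type $m$, and $w(x)=\EE_x[\zeta]\ge1$. Then
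\begin{equation}\label{hw}
(\Le-\chi)h_m=-\chi_m,\qquad(\Le-\chi)w=-1 .
\end{equation}
Let $\Q$ be the generator of the Markov chain on $\M_0$ with jump rates
\[
r_\e(m,m')=h_{m'}(m)/w(m),\qquad m\ne m'.
\]

\begin{thm}\label{t:red}
For every $\eta>0$ and every compact set $K$,
\[
\lim_{\e\to0}\ \sup_{t\ge e^{\eta/\e}}\ \sup_{x\in K}\Big|u_\e(t,x)-\sum_{m,m'}h_m(x)\,e^{t\Q}(m,m')\,u_0(m')\Big|=0 .
\]
If $K\subset\D(m)$, then $h_m\to1$ uniformly on $K$, and $e^{\eta/\e}$ may be replaced by any $T_\e\to\infty$.
\end{thm}

\subsection{Multi-scale structure of parabolic equations}
A \emph{forest} is a set of arrows $m\to m'$ on $\M_0$, without cycles, with at most one arrow issued from each point. Points issuing no arrow are \emph{roots}. The \emph{weight} of a forest is the product of the rates of its arrows. For $0\le k<n$, let $Z_k$ be the total weight of the forests with $k$ arrows. Let $Z_k(m,m')$ be the total weight of those in which the arrows lead from $m$ to the root $m'$. Put
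\[
\Pi_k(m,m')=Z_k(m,m')/Z_k,\qquad\vartheta_k=Z_{k-1}/Z_k\quad(k\ge1).
\]
A sequence $\e\to0$ is \emph{regular} if all $\Pi_k$ and all $\vartheta_k/\vartheta_{k+1}$ converge along it.

\begin{thm}\label{t:hier}
Every sequence $\e\to0$ has a regular subsequence. Along a regular sequence there are scales
\[
1=\theta_\e^{(0)}\prec\theta_\e^{(1)}\prec\dots\prec\theta_\e^{(\mathfrak q)}\prec\theta_\e^{(\mathfrak q+1)}=\infty,
\]
with $\theta^{(1)}_\e,\dots,\theta_\e^{(\mathfrak q)}$ chosen among the $\vartheta_k$. For $1\le p\le\mathfrak q+1$ there are a family $\mathscr V^{(p)}$ of disjoint subsets $\M\subset\M_0$, probability measures $\pi^{(p)}_\M$ with support $\M$, and probability vectors $\mathfrak a^{(p-1)}(m,\cdot)$ on $\mathscr V^{(p)}$. For $p\le\mathfrak q$ there is a Markov semigroup $p^{(p)}_t$ on $\mathscr V^{(p)}$. These objects satisfy the following, for all $m\in\M_0$ and $x\in\D(m)$.
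\begin{itemize}
\item[(a)] For $p\le\mathfrak q$ and $t>0$,
\[
\lim u_\e(t\theta^{(p)}_\e,x)=\sum_{\M,\M'\in\mathscr V^{(p)}}\mathfrak a^{(p-1)}(m,\M)\,p^{(p)}_t(\M,\M')\,\pi^{(p)}_{\M'}(u_0).
\]
\item[(b)] If $\theta^{(p-1)}_\e\prec\varrho_\e\prec\theta^{(p)}_\e$, then $\lim u_\e(\varrho_\e,x)=\sum_{\M}\mathfrak a^{(p-1)}(m,\M)\,\pi^{(p)}_\M(u_0)$.
\item[(c)] $\mathscr V^{(1)}$ consists of all singletons. Each closed irreducible class of $p^{(p)}_t$ merges into one element of $\mathscr V^{(p+1)}$, and all elements arise in this way. The numbers $|\mathscr V^{(p)}|$ decrease strictly to $1$. For $p=\mathfrak q+1$, assertion (b) holds for all $x\in\R^d$.
\end{itemize}
\end{thm}

\subsection{Eyring--Kramers formula}
Assume (A3). Let $I(\phi)=\frac14\int|\dot\phi-b(\phi)|^2dt$ be the action. The quasi-potential $V(x,y)$ is its infimum over all paths from $x$ to $y$, of any duration. The \emph{cost} of a forest is the sum of $V$ over its arrows, and $\mathcal V_k$ is the least cost of a forest with $k$ arrows. A pair $(m,m')$ is \emph{essential} if, for some $k$, the arrow $m\to m'$ belongs to a forest with $k$ arrows and cost $\mathcal V_k$.

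\begin{defn}
Fix $m\ne m'$ in $\M_0$, and put $V_m=V(m,\cdot)$ and $W=V(\cdot,m')$. The pair $(m,m')$ satisfies \emph{condition} (S) if every equilibrium $\sigma\ne m,m'$ with $V_m(\sigma)+W(\sigma)=V(m,m')$ has exactly two unstable orbits, one converging to $m'$ and the other to a different point of $\M_0$, and exactly one unstable eigenvalue, denoted by $\mu_\sigma>0$.

An \emph{instanton} is a non-constant curve $\gamma\colon\R\to\R^d$, taken up to time shifts, with $\gamma(-\infty)=m$ and $I(\gamma|_{(-\infty,t]})+W(\gamma(t))=V(m,m')$ for all $t$.
\end{defn}

We shall see that under (S) each instanton converges to such a saddle $\sigma$, and that $V_m$ and $W>0$ are smooth near each point $\gamma(t)$. The matrix $\nabla^2(V_m+W)(\gamma(t))$ annihilates $\dot\gamma(t)$, and its rank does not depend on $t$. We call $\gamma$ \emph{non-degenerate} if this rank is $d-1$. Put $\varphi=-\sqrt{2W}$ and $\nu(m)=[\det\nabla^2V_m(m)]^{-1/2}$.

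\begin{thm}\label{t:EK}
Assume {\rm(A3)}, and let $(m,m')$ satisfy {\rm(S)}.
\begin{enumerate}
\item If all instantons are non-degenerate, there are finitely many of them, and
\[
r_\e(m,m')\sim e^{-V(m,m')/\e}\sum_\gamma\kappa(\gamma),
\]
where
\begin{equation}\label{kappa}
\kappa(\gamma)=\frac{\mu_\sigma}{2\pi\nu(m)}\,\lim_{t\to\infty}\frac{\exp\big\{-\int_{-\infty}^t(\dv b+\Delta V_m)(\gamma(s))\,ds\big\}}{\big|\det(\nabla^2V_m+\varphi\nabla^2\varphi)(\gamma(t))\big|^{1/2}}\ \in(0,\infty).
\end{equation}
\item If $\nabla^2V_m(\gamma(t))$ tends to an invertible matrix $\mathbb H$ as $t\to\infty$, then $\gamma$ is non-degenerate and
\[
\kappa(\gamma)=\frac{\mu_\sigma}{2\pi}\sqrt{\frac{\det\nabla^2V_m(m)}{|\det\mathbb H|}}\ \exp\Big\{-\int_\R(\dv b+\Delta V_m)(\gamma(s))\,ds\Big\}.
\]
\item If $b$ is real-analytic, then, with no non-degeneracy assumption,
\[
r_\e(m,m')\sim c\,\e^{-a}|\log\e|^{j}e^{-V(m,m')/\e}
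\]
for some $c>0$, $a\in\mathbb Q$ and integer $j\ge0$.
\end{enumerate}
\end{thm}

Assertion (2) is the formula predicted in \cite{BR}.

\begin{cor}\label{c:full}
Assume {\rm(A3)} and that every essential pair satisfies {\rm(S)}. Suppose that $b$ is real-analytic, or that all instantons of essential pairs are non-degenerate. Then the whole family $\e\to0$ is regular. In the second case one may take $\theta^{(p)}_\e=e^{d^{(p)}/\e}$, where the $d^{(p)}$ are the distinct values of $\mathcal V_k-\mathcal V_{k-1}$. The limits in Theorem \ref{t:hier} are then determined by the constants \eqref{kappa}, through \eqref{forest} below.

If $n=2$, the mean hitting time of $\E(m')$ from $m$ is equivalent to $1/r_\e(m,m')$.
\end{cor}

\subsection{Drifts with a potential}\label{s:pot}
Let $b=-(\nabla U+\ell)$ with $\ell\cdot\nabla U=0$, where $U$ is a smooth Morse function with the growth assumed in \cite{LLS2}:
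\[
U/|x|\to\infty,\qquad x\cdot\nabla U/|x|\to\infty,\qquad|\nabla U|-2\Delta U\to\infty\qquad(|x|\to\infty).
\]
Then (A1) and (A3) hold, and $\M_0$ is the set of local minima. Let $b^*=-(\nabla U-\ell)$. Let $\Theta(m,m')$ be the least possible maximum of $U$ along a path from $m$ to $m'$. For a saddle $\sigma$ of index one put $\omega(\sigma)=\mu_\sigma/(2\pi\sqrt{|\det\nabla^2U(\sigma)|})$.

\begin{thm}\label{t:pot}
The numbers $\mathcal V_k$ depend only on $U$.
\begin{enumerate}
\item Let $\dv\ell=0$. With or without {\rm(iii)}, one may take $\theta^{(p)}_\e=e^{d^{(p)}/\e}$ along every regular sequence. Under {\rm(iii)} the whole family is regular.
\item Let $\dv\ell$ be arbitrary, and let $b$ and $b^*$ both satisfy {\rm(iii)}. Then the second case of Corollary \ref{c:full} applies, and for every essential pair
\[
r_\e(m,m')\sim\frac{e^{-[\Theta(m,m')-U(m)]/\e}}{\nu(m)}\sum_\sigma\omega(\sigma)\exp\int_\R\dv\ell(\gamma_\sigma(t))\,dt .
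\]
The sum is over the saddles of index one and height $\Theta(m,m')$ which are joined to $m'$ by an orbit of $b$ and to $m$ by an orbit $\gamma_\sigma$ of $b^*$.
\end{enumerate}
\end{thm}

Assertion (1) recovers the convergence proved in \cite{LLS2}, and shows that the time scales do not depend on (iii). The existence of the limits does depend on it.

\begin{thm}\label{t:cex}
There is a drift on $\R^3$ as above, with $\dv\ell=0$, for which the following holds. For some $m\in\M_0$, some $u_0$, some non-constant continuous periodic function $F$, and all $D$ in a non-empty open interval,
\[
u_\e(e^{D/\e},m)=F(\log(1/\e))+o(1).
\]
\end{thm}

\subsection{Organization of the article}
Sections \ref{s:prel} and \ref{s:red} prove Theorems \ref{t:red} and \ref{t:hier}. Sections \ref{s:V}--\ref{s:EK} prove Theorem \ref{t:EK} and its corollary. Sections \ref{s:proofpot} and \ref{s:cex} prove the last two theorems.

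\section{Preliminary estimates}\label{s:prel}

Constants $c,C>0$ do not depend on $\e$, and estimates are stated for small $\e$. We use freely the large deviation principle with action $I$ on bounded time intervals, which is uniform over compact sets of starting points \cite{FW}.

\begin{lem}\label{l:grad}
Let $g\ge0$ solve $\e\Delta g+\beta\cdot\nabla g+qg=f$ in $B(x,2\e)$, with $|\beta|,|q|\le C$. Then $\e|\nabla g(x)|\le C'(g(x)+\e\|f\|_\infty)$.
\end{lem}

\begin{proof}
In the variable $(y-x)/\e$ the equation reads $\Delta g+\beta\cdot\nabla g+\e qg=\e f$. Apply the Harnack inequality and the interior $W^{2,p}$ estimate \cite[Theorems 8.17, 8.18, 9.11]{GT}.
\end{proof}

By \eqref{hw} and $w\ge1$, it follows that
\begin{equation}\label{flat}
h_{m'}(x)\sim h_{m'}(m)\quad(m'\neq m),\qquad w(x)\sim w(m),\qquad\text{uniformly in }x\in\B_m .
\end{equation}
Applying the lemma to $g-\inf_{B(x,2\e)}g$ gives a second consequence:
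\begin{equation}\label{C1}
\text{if $f=0$ and $g_\e$ tends uniformly to a continuous function, then }\e\nabla g_\e\to0
\end{equation}
locally uniformly.

We recall the following stability estimate \cite[Chapter 4]{FW}. There is $c_0>0$ such that, for each compact $K\subset\D(m)$ and all large $T$,
\begin{equation}\label{stab}
\inf_{x\in K}\PP_x\big[x_\e(t)\in\E(m)\text{ for all }t\in[T,e^{c_0/\e}]\big]\to1 .
\end{equation}
For starting points in $\B_m$ one may take $T=0$.

\begin{lem}\label{l:basic}
Fix a compact set $K$, $0<\eta<\min(c_0,1)$ and $N,\delta>0$. Put $T_\e=e^{\eta/\e}$. The following hold uniformly in $x\in K$.
\begin{enumerate}
\item For some compact $K'$, we have $\PP_x[x_\e(t)\notin K']\le e^{-N/\e}$ for all $t$, and the probability of leaving $K'$ before time $e^{1/\e}$ is at most $e^{-N/\e}$.
\item $w(x)\le T_\e$ and $\EE_x[\zeta;\,\zeta>T_\e]\le e^{-N/\e}$.
\item Uniformly in $t\ge T_\e$, with probability tending to one, some mark occurs before $t$ and $x_\e(t)$ is within distance $\delta$ of the type of the last such mark.
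\item $h_m(x)\ge e^{-C/\e}$. If $K\subset\D(m)$, then $h_m(x)\to1$.
\item Uniformly in $y,z\in\E(m)$ and $t\ge T_\e$, the laws of $x_\e(t)$ under $\PP_y$ and $\PP_z$ are at total variation distance $o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (A1), $f=e^{\Phi/\e}$ satisfies $\Le f\le-f+e^{C/\e}$. Hence $\EE_xf(x_\e(t))\le f(x)+e^{C/\e}$, and the level $\{\Phi=R\}$ is reached before time $t$ with probability at most $(f(x)+te^{C/\e})e^{-R/\e}$. This gives (1).

We next claim that for small $\delta$, $y\in B(m,\delta)$, $S\subset B(m,\delta)$ and $t\in[1,2]$,
\begin{equation}\label{minor}
\PP_y[x_\e(t)\in S]\ge e^{-C\delta^2/\e}|S|^2 ,
\end{equation}
with $C$ independent of $\delta$. Indeed, $y+\sqrt{2\e}B$ stays in $B(m,2\delta)$ and ends in $S$ with probability at least $e^{-C\delta^2/\e}|S|$. On this ball $|b|\le C\delta$. So \eqref{minor} follows from Girsanov's formula and the Cauchy--Schwarz inequality.

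By (A2) and compactness, there is $T$ such that each point of $K_0$ is joined to $\bigcup_mB(m,\delta/2)$ in time $T$ by a path of action less than $\eta/8$. By \eqref{minor} with $S=\B_m$ and $\delta$ small, a trial of length $T+2$ started in $K_0$ produces a mark with probability at least $e^{-\eta/4\e}$. By (A1), the mean hitting time of $K_0$ from $y$ is at most $\Phi(y)$, and $\Le\Phi\le C$ everywhere. Thus the mean time between trials is bounded, and
\[
w\le\Phi+Ce^{\eta/4\e}\quad\text{on }\R^d .
\]
So from any compact set a mark occurs before time $e^{\eta/2\e}$ with probability at least $1/2$. Iterating and using (1), we get $\PP_x[\zeta>T_\e]\le e^{-N'/\e}$ for every $N'$. Finally,
\[
\EE_x[\zeta;\zeta>T_\e]=\EE_x[T_\e+w(x_\e(T_\e));\zeta>T_\e],
\]
and (2) follows from the Cauchy--Schwarz inequality and $\Phi^2\le Cf$.

For (3), all the following events have probability tending to one. By (1), $x_\e(t-T_\e)\in K'$. By (2), a mark, say of type $m$, occurs within a further time $\sqrt{T_\e}$. By \eqref{stab}, the process then stays in $\E(m)$ until time $t$. During a final interval of fixed large length it follows the flow, and so it ends near $m$.

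The second part of (4) follows from (2) and \eqref{stab}. For the first part, follow a fixed path to $\E(m)$ while the clock does not ring.

By \eqref{minor}, the laws at time $1$ from two points of $B(m,\delta)$ are at distance at most $1-e^{-C\delta^2/\e}$. Choose $\delta$ so that $C\delta^2<\eta/2$, and then $T$ so that the flow at time $T$ maps $\E(m)$ into $B(m,\delta/2)$. Two copies started in $\E(m)$ can be coupled in time $T+1$ with probability at least $\frac12e^{-\eta/2\e}$. By \eqref{stab}, with probability tending to one this attempt can be repeated until time $T_\e$. This proves (5).
\end{proof}

\section{Proof of Theorems \ref{t:red} and \ref{t:hier}}\label{s:red}

\subsection{Approximate semigroups}
The next lemma lets us pass from resolvents to fixed times.

\begin{lem}\label{l:semi}
Let $M_\e(t)$, $t>0$, be $n\times n$ matrices with entries in $[0,1]$, and let $0<a_\e\to0$. Suppose that, uniformly in $s,t\ge a_\e$, the rows of $M_\e(t)$ sum to $1+o(1)$ and $M_\e(s+t)=M_\e(s)M_\e(t)+o(1)$. Then every sequence has a subsequence along which $M_\e$ converges, locally uniformly on $(0,\infty)$, to a continuous semigroup of stochastic matrices.
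\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli argument it suffices to show that $M_\e(t_\e+s_\e)-M_\e(t_\e)\to0$ whenever $t_\e\to t>0$ and $0\le s_\e\to0$. We may assume $s_\e\ge n!\,a_\e$, by comparing both terms with $M_\e(t_\e+s_\e+n!\,a_\e)$.

Along a subsequence, $M_\e(s_\e/n!)$ tends to a stochastic matrix $R$, and $M_\e(s_\e)\to A=R^{n!}$. The eigenvalues of $R$ of modulus one are semisimple and are roots of unity of order at most $n$. Hence $A^k$ converges as $k\to\infty$. For fixed $k$,
\[
M_\e(t_\e+s_\e)-M_\e(t_\e)=(A^{k+1}-A^k)M_\e(t_\e-ks_\e)+o(1).
\]
Let $\e\to0$ and then $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:red}}
We may assume that $\eta$ is small. Put $P_\e(t)(m,m')=\PP_m[x_\e(t)\in\E(m')]$ and $S_\e=e^{\eta/2\e}$. By the Markov property and Lemma \ref{l:basic}-(3), (5), we have $P_\e(s+t)=P_\e(s)P_\e(t)+o(1)$ uniformly in $s,t\ge S_\e$.

By Lemma \ref{l:basic}-(2) and \eqref{stab}, $\PP_x[x_\e(S_\e)\in\E(m)]=h_m(x)+o(1)$ on $K$, and $P_\e(S_\e)\to\mathrm{Id}$. Conditioning at time $S_\e$ and using the continuity of $u_0$, we obtain
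\[
u_\e(t,x)=\sum_{m,m'}h_m(x)P_\e(t)(m,m')u_0(m')+o(1),
\]
uniformly in $x\in K$ and $t\ge e^{\eta/\e}$. It remains to show that $P_\e(\varrho_\e)-e^{\varrho_\e\Q}\to0$ whenever $\varrho_\e\ge e^{\eta/\e}$.

Lemma \ref{l:semi} applies both to $P_\e(t\varrho_\e)$ and to $e^{t\varrho_\e\Q}$. So it suffices to compare their Laplace transforms. Fix $\lambda>0$, put $\lambda_\e=\lambda/\varrho_\e$, and let $\mathsf e$ be an independent exponential time of rate $\lambda_\e$. Count time $0$ as a mark of type $m$. By Lemma \ref{l:basic}-(3),
\begin{equation}\label{last}
\int_0^\infty\lambda e^{-\lambda t}P_\e(t\varrho_\e)(m,m')\,dt=\PP_m[\text{the last mark before $\mathsf e$ has type }m']+o(1).
\end{equation}
The positions at the successive marks form a Markov chain on $\bigcup_m\B_m$. We send it from $\B_m$ to an absorbing state $\dagger_m$ if $\mathsf e$ precedes the next mark. By Lemma \ref{l:basic}-(2), (4) and \eqref{flat}, uniformly in $x\in\B_m$, its transition probabilities to $\B_{m'}$, $m'\neq m$, and to $\dagger_m$ are
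\[
\EE_x[e^{-\lambda_\e\zeta};\text{type }m']\sim h_{m'}(m),\qquad1-\EE_x[e^{-\lambda_\e\zeta}]\sim\lambda_\e w(m).
\]

We now use \cite[Chapter 6, Lemma 3.3]{FW}. It concerns a chain on a space divided into $L$ cells, whose transition probabilities from cell $i$ to cell $j\ne i$ lie between $a^{-1}p_{ij}$ and $ap_{ij}$. It states that the absorption probabilities are within a factor $a^{4^L}$ of those of the finite chain with jump rates $p_{ij}$. Dividing all rates out of $m$ by $w(m)$ does not change the latter. Hence the probability in \eqref{last} is equivalent to $\lambda_\e(\lambda_\e-\Q)^{-1}(m,m')$, as required.

Finally, let $K\subset\D(m)$. By \eqref{stab}, $u_\e(t,x)\to u_0(m)$ uniformly for $T_\e\le t\le e^{\eta/\e}$. At $t=e^{\eta/\e}$ the first part gives $e^{t\Q}\to\mathrm{Id}$. Taking determinants, we get
\begin{equation}\label{slow}
e^{\eta/\e}Z_1\to0,\qquad Z_1=-\operatorname{tr}\Q .
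\end{equation}
So $e^{t\Q}\to\mathrm{Id}$ uniformly in $t\le e^{\eta/\e}$, which completes the proof. \qed

\subsection{Proof of Theorem \ref{t:hier}}
Let $F$ and $G$ be forests with $k-1$ and $k+1$ arrows. Since $G$ has fewer roots, some tree of $F$ contains no root of $G$. Exchange between $F$ and $G$ the arrows issued from the vertices of this tree. No arrow of $F$ enters or leaves the tree, so no cycle is created. We obtain two forests with $k$ arrows and the same product of weights. Therefore $Z_{k-1}Z_{k+1}\le CZ_k^2$, that is, $\vartheta_k\le C\vartheta_{k+1}$. The quantities defining regularity are thus bounded, and regular subsequences exist.

Fix a regular sequence. Let $k_1<\dots<k_{\mathfrak q-1}$ be the indices with $\vartheta_k\prec\vartheta_{k+1}$. Put $k_0=0$, $k_{\mathfrak q}=n-1$, $\theta^{(p)}_\e=\vartheta_{k_p}$ and $\Pi^{(p)}=\lim\Pi_{k_p}$. By \eqref{slow}, $\theta^{(1)}_\e\succ1$. The graph formula for absorption probabilities \cite[Chapter 6, \S3]{FW} gives
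\begin{equation}\label{forest}
\lambda(\lambda-\varrho\,\Q)^{-1}=\frac{\sum_kZ_k(\varrho/\lambda)^k\,\Pi_k}{\sum_kZ_k(\varrho/\lambda)^k}.
\end{equation}
The ratio of the $k$-th weight to the preceding one is $\varrho/(\lambda\vartheta_k)$.

If $\theta^{(p)}_\e\prec\varrho_\e\prec\theta^{(p+1)}_\e$, the term $k_p$ dominates. By Lemma \ref{l:semi}, $e^{t\varrho_\e\Q}\to\Pi^{(p)}$ for all $t>0$. So $\Pi^{(p)}$ is a stochastic idempotent. Its rank equals its trace, which is $n-k_p$.

If $\varrho_\e=\theta^{(p)}_\e$, the terms $k_{p-1}\le k\le k_p$ dominate, and their ratios have positive limits. So $e^{t\varrho_\e\Q}$ tends to a continuous semigroup $R_t$. The matrix $\int_0^\infty\lambda e^{-\lambda t}R_t\,dt$ tends to $\Pi^{(p-1)}$ as $\lambda\to\infty$ and to $\Pi^{(p)}$ as $\lambda\to0$. It follows that $R_t=\Pi^{(p-1)}R_t\Pi^{(p-1)}$, that $R_{0+}=\Pi^{(p-1)}$, and that $R_\infty=\Pi^{(p)}$.

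Let $\mathscr V^{(p)}$ be the family of recurrent classes of $\Pi^{(p-1)}$. Let $\pi^{(p)}_\M$ be their invariant laws and $\mathfrak a^{(p-1)}(m,\M)$ the absorption probabilities. Then $\Pi^{(p-1)}=\sum_\M\mathfrak a^{(p-1)}(\cdot,\M)\,\pi^{(p)}_\M$, and
\[
p^{(p)}_t(\M,\M')=\pi^{(p)}_\M R_t\,\mathfrak a^{(p-1)}(\cdot,\M')
\]
is a Markov semigroup. Assertions (a)--(c) now follow from Theorem \ref{t:red}. \qed

\section{Analysis of the quasi-potential}\label{s:V}

From now on we assume (A3). The function $V$ is locally Lipschitz and satisfies the triangle inequality. By density, $\min_mV(x,m)=0$ for all $x$. By (A1), $\frac d{dt}\Phi(\phi)\le\frac14|\dot\phi-b|^2$ outside $K_0$, so paths of bounded action starting in a compact set stay in a compact set. We use two more standard facts.
\begin{itemize}
\item[(F1)] Let $K$ be a compact set without equilibria. A path staying in $K$ for a time $T$ has action at least $cT-C$. The process does so with probability at most $e^{-(cT-C)/\e}$ \cite[Chapter 6, Lemma 1.9]{FW}.
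\item[(F2)] Let paths with actions tending to $0$ start at points tending to an equilibrium $\sigma$, and let them first reach a small sphere around $\sigma$ at points $z_k$. Then every limit point of $z_k$ lies on the local unstable manifold of $\sigma$. Indeed, the paths, read backwards from $z_k$, converge to an orbit that stays in the ball for all negative times.
\end{itemize}

\subsection{Logarithmic estimates}
Let $\tau_A$ denote the hitting time of $A$.

\begin{lem}\label{l:LD}
For every compact $K$ and $\eta>0$ there is $\delta>0$ such that
\[
\PP_x[\tau_{B(y,\delta)}\le\zeta]\le e^{-(V(x,y)-\eta)/\e},\qquad x,y\in K .
\]
Moreover, $-\e\log h_{m'}\to V(\cdot,m')$ locally uniformly, and $-\e\log r_\e(m,m')\to V(m,m')$.
\end{lem}

\begin{proof}
Fix $N>\max_{K\times K}V$. By Lemma \ref{l:basic} and (F1), there is $T$ such that the following holds outside an event of probability $e^{-N/\e}$. We have $\zeta\le e^{\delta/\e}$, and until time $e^{\delta/\e}$ the process comes within distance $\delta$ of an equilibrium in every time interval of length $T$.

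Suppose also that $\tau_{B(y,\delta)}\le\zeta$, and erase the loops from the sequence of equilibria so visited. We obtain points $c_0=x,c_1,\dots,c_l,c_{l+1}=y$, where $c_1,\dots,c_l$ are distinct equilibria. During successive time intervals of length at most $T+1$, all before time $e^{\delta/\e}$, the process passes from $\overline B(c_i,\delta)$ to $\overline B(c_{i+1},\delta)$.

Condition on the past up to the completion of one passage. Sum over the unit time intervals in which the next passage may start, and use the strong Markov property and the large deviation upper bound. The next passage then has probability at most $e^{(C\delta-V(c_i,c_{i+1}))/\e}$. The number of possible sequences is bounded, so the first claim follows from the triangle inequality.

Taking $y=m'$ gives the upper bound on $h_{m'}$. For the lower bound, follow an almost optimal path to $m'$ while the clock does not ring, and use Lemma \ref{l:basic}-(4). The last claim follows since $1\le w(m)\le e^{o(1)/\e}$.
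\end{proof}

\subsection{Neighborhoods of sinks and saddles}
Minimizers of $I$ are smooth. With $p=\frac12(\dot\phi-b)$, they solve Hamilton's equations for $\mathsf H(x,p)=|p|^2+b(x)\cdot p$:
\begin{equation}\label{ham}
\dot\phi=b(\phi)+2p,\qquad\dot p=-Db(\phi)^{\mathsf T}p .
\end{equation}
Near a sink $m$, the graph of $\nabla V_m$ is the local unstable manifold of $(m,0)$ for \eqref{ham}; see \cite{DD}. Thus $V_m$ is smooth there, $\nabla^2V_m(m)$ is positive definite, and $|\nabla V_m|^2+b\cdot\nabla V_m=0$. The optimal curves from $m$ are the orbits of $\beta_m=b+2\nabla V_m$.

Fix $\varnothing\ne J\subsetneq\M_0$, and put
\[
W=\min_{m'\in J}V(\cdot,m'),\qquad h=\sum_{m'\in J}h_{m'},\qquad\D_J=\Big\{\min_{m\in\M_0\setminus J}V(\cdot,m)>0\Big\}.
\]
The set $\D_J$ is open and $W=0$ on it. By Lemma \ref{l:LD}, $h\to1$ locally uniformly on $\D_J$. A \emph{gate to $J$} is an equilibrium $\sigma$ with exactly one unstable eigenvalue whose two unstable orbits $\Gamma_\pm$ satisfy $\Gamma_+\subset\D_J$ and $W>0$ on $\Gamma_-$. The saddles in (S) are gates to $\{m'\}$.

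\begin{lem}\label{l:gate}
Near a gate $\sigma$ there is a smooth function $\varphi$ such that $W=\frac12\min(\varphi,0)^2$ and
\begin{equation}\label{eik}
b\cdot\nabla\varphi=\varphi|\nabla\varphi|^2,\qquad\varphi(\sigma)=0,\qquad|\nabla\varphi(\sigma)|^2=\mu_\sigma .
\end{equation}
The field $\beta=b-2\varphi\nabla\varphi$ has a hyperbolic sink at $\sigma$.
\end{lem}

\begin{proof}
Let $A=Db(\sigma)$, and let $v$ be a unit vector with $A^{\mathsf T}v=\mu_\sigma v$. The subspace $\{p=-\mu_\sigma(v\cdot x)v\}$ is invariant under the linearization of \eqref{ham} at $(\sigma,0)$. On it $\dot x=(A-2\mu_\sigma v\otimes v)x$, and this matrix has the eigenvalue $-\mu_\sigma$ and the stable eigenvalues of $A$. So this is the stable subspace.

The stable manifold of $(\sigma,0)$ is Lagrangian and lies in $\{\mathsf H=0\}$. Hence it is locally a graph $p=-\nabla W_\sigma$, with $W_\sigma(\sigma)=0$ and $\nabla^2W_\sigma(\sigma)=\mu_\sigma v\otimes v$. It contains the stable hypersurface of $b$, with $p=0$. So $W_\sigma$ vanishes to second order on that hypersurface, and $W_\sigma=\frac12\varphi^2$ with $\varphi$ smooth. Choose the sign so that $\varphi>0$ on $\Gamma_+$. The equation $\mathsf H=0$ gives \eqref{eik}, and $D\beta(\sigma)=A-2\mu_\sigma v\otimes v$.

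Let $x$ be close to $\sigma$. If $\varphi(x)>0$, its orbit passes close to $\Gamma_+$ and enters $\D_J$. Hence $W=0$ on $\{\varphi\ge0\}$ near $\sigma$. If $\varphi(x)<0$, the orbit of $\beta$ leads to $\sigma$ with action $W_\sigma(x)$, so $W(x)\le W_\sigma(x)$.

For the converse, note that $\frac14|\dot\phi-b|^2\ge-\frac d{dt}W_\sigma(\phi)$. A path that reaches $\{\varphi=0\}$ inside a fixed small ball thus costs at least $W_\sigma(x)$. A path that leaves the ball earlier and goes on to $J$ costs at least a fixed $c>0$, by (F2) and because $W>0$ on $\Gamma_-$.
\end{proof}

\subsection{Smoothness along optimal curves}
For every $T>0$,
\begin{equation}\label{dp}
W(x)=\min\{I(\phi)+W(\phi(T)):\ \phi\colon[0,T]\to\R^d,\ \phi(0)=x\}.
\end{equation}
A curve is \emph{calibrated} if on each time interval its action equals the decrease of $W$. By \eqref{dp}, a calibrated curve defined on $[0,\infty)$ starts from each point. Calibrated curves solve \eqref{ham}, with $p=-\nabla W$ where $W$ is smooth. The next argument is classical in the calculus of variations; see \cite[Chapter 6]{CS}.

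\begin{lem}\label{l:smooth}
Let $\gamma$ be calibrated on $[-1,\infty)$, satisfy $W(\gamma(t))>0$, and converge to a gate. For each $t\ge0$, the function $W$ is smooth near $\gamma(t)$, and $\gamma$ is the only calibrated curve issued from $\gamma(t)$. If $b$ is real-analytic, so is $W$ near $\gamma(t)$.
\end{lem}

\begin{proof}
Take $t=0$. A calibrated curve from $\gamma(0)$, preceded by $\gamma|_{[-1,0]}$, is calibrated. It therefore solves \eqref{ham} and equals $\gamma$.

By Lemma \ref{l:gate}, $W$ is smooth near $\gamma(T)$ for large $T$. Let $F(z)$ be the position at time $0$ of the solution of \eqref{ham} equal to $(z,-\nabla W(z))$ at time $T$. A kernel vector of $DF(\gamma(T))$ yields a Jacobi field $\xi$ on $[0,T]$ with $\xi(0)=0$. Extend $\xi$ by zero to $[-1,0]$. It annihilates the second variation of $I(\phi)+W(\phi(T))$ with $\phi(-1)$ fixed. This quadratic form is non-negative, so $\xi$ minimizes it and is $C^1$. Hence $\dot\xi(0)=0$ and $\xi\equiv0$. So $F$ is a local diffeomorphism.

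By compactness and uniqueness, the minimizers in \eqref{dp} converge to $\gamma$ as $x\to\gamma(0)$. They end at points $z$ near $\gamma(T)$ with $p(T)=-\nabla W(z)$, so $z=F^{-1}(x)$. Thus $W$ is smooth near $\gamma(0)$. For analytic $b$, the invariant manifolds, $F$ and $W$ are analytic.
\end{proof}

The same proof, with time reversed, shows that $V_m$ is smooth near each point of an instanton.

\section{Analysis of the committor and of the invariant density}

\subsection{The committor}
\begin{prop}\label{p:h}
Let $\gamma$ be as in Lemma \ref{l:smooth}, with limit $\sigma$. Near $\gamma([0,\infty))$ there is a smooth function $\mathsf K>0$ with
\begin{equation}\label{K}
\frac d{dt}\log\mathsf K(\gamma(t))=\Delta W(\gamma(t)),\qquad\lim_{t\to\infty}\sqrt{2\pi}\,|\varphi(\gamma(t))|\,\mathsf K(\gamma(t))=1 ,
\end{equation}
such that, uniformly in a neighborhood of $\gamma(0)$,
\[
h\sim\sqrt\e\,\mathsf K\,e^{-W/\e},\qquad\e\nabla\log h\to-\nabla W .
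\]
\end{prop}

\begin{proof}
\emph{Step 1: barriers.} By Lemmata \ref{l:gate} and \ref{l:smooth}, the formula $\varphi=-\sqrt{2W}$ extends $\varphi$ smoothly to a neighborhood of $\gamma([0,\infty))\cup\{\sigma\}$, and the first equation in \eqref{eik} holds there. The momentum of $\gamma$ never vanishes, by \eqref{ham}, so we may assume $\nabla\varphi\ne0$. Let $\mathcal O$ be the basin of $\sigma$ for $\beta$ inside this neighborhood. It is open and contains $\gamma([0,\infty))$. With $y_t$ the orbit of $\beta$ from $x\in\mathcal O$, set
\[
\psi(x)=\int_0^\infty\Delta\varphi(y_t)\,e^{-\int_0^t|\nabla\varphi(y_s)|^2ds}\,dt .
\]
The derivatives of the flow decay exponentially, so $\psi$ is smooth. It solves $\beta\cdot\nabla\psi-|\nabla\varphi|^2\psi=-\Delta\varphi$. Since $\beta\cdot\nabla\varphi=-\varphi|\nabla\varphi|^2$, the function $\mathsf K=e^{-\varphi\psi}/(\sqrt{2\pi}\,|\varphi|)$ satisfies \eqref{K}.

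Let $G\Subset\mathcal O\setminus\M_0$ be an open neighborhood of $\gamma([0,\infty))\cup\{\sigma\}$. Let $\Psi$ be the standard normal distribution function, and fix $a>0$. Put $\varphi_\pm=\varphi+\e(\psi\pm a)$ and $g_\pm=\Psi(\varphi_\pm/\sqrt\e)$. Since $\Psi''(z)=-z\Psi'(z)$,
\[
\Le g_\pm=\frac{\Psi'}{\sqrt\e}\big\{b\cdot\nabla\varphi_\pm+\e\Delta\varphi_\pm-\varphi_\pm|\nabla\varphi_\pm|^2\big\}=\sqrt\e\,\Psi'\big\{\mp a|\nabla\varphi|^2+O(\e)\big\}.
\]
Thus $\Le g_+\le0\le\Le g_-$ in $G$. On compact subsets of $\{\varphi<0\}$,
\begin{equation}\label{gpm}
g_\pm\sim e^{\pm a|\varphi|}\sqrt\e\,\mathsf K\,e^{-W/\e}.
\end{equation}

\emph{Step 2: the boundary of $G$.} Let $y\in\partial G$ satisfy $V(\gamma(0),y)+W(y)=W(\gamma(0))$. We claim that $y\in\D_J$ and $\varphi(y)>0$.

Take almost optimal paths from $\gamma(0)$ to $y$. Their limits on bounded time intervals are calibrated, hence equal to $\gamma$. Since $y$ is not on $\gamma$, the durations diverge, and we obtain $V(\gamma(0),y)\ge W(\gamma(0))+V(\sigma,y)$. So $V(\sigma,y)=W(y)=0$. By (F2), $V(z,y)=0$ for some $z\in\Gamma_+\cup\Gamma_-$. Then $W(z)=0$, so $z\in\Gamma_+\subset\D_J$. By the triangle inequality, $y\in\D_J$.

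As $W(y)=0$, we have $\varphi(y)\ge0$. If $\varphi(y)=0$, the orbit of $b$ from $y$ tends to $\sigma$. From there $\Gamma_-$, and then $\M_0\setminus J$, is reached at no cost. This contradicts $y\in\D_J$ and proves the claim.

By compactness, $\partial G$ is the disjoint union of a compact subset $\partial_1$ of $\D_J\cap\{\varphi>0\}$ and a set $\partial_2$ such that
\[
V(x,y)+W(y)\ge W(x)+2c\qquad\text{for }y\in\partial_2\text{ and $x$ near }\gamma(0).
\]

\emph{Step 3: comparison.} Let $X$ be the exit point from $G$, which is reached before $\zeta$. On $\partial_1$, the functions $h$ and $g_\pm$ tend to $1$ uniformly. On $\partial_2$ they are at most $e^{-(W-o(1))/\e}$. Cover $\partial_2$ by finitely many small balls and apply Lemma \ref{l:LD}. For $g=h,g_+,g_-$ and $x$ near $\gamma(0)$ we get
\[
\EE_x[g(X)]=(1+o(1))\,\PP_x[X\in\partial_1]+O(e^{-(W(x)+c)/\e}).
\]
Now $h(x)=\EE_xh(X)$, $\EE_xg_+(X)\le g_+(x)$ and $\EE_xg_-(X)\ge g_-(x)$. Hence $(1-o(1))g_-\le h\le(1+o(1))g_+$ near $\gamma(0)$. Use \eqref{gpm} and let $a\to0$.

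Finally, $k=h\,e^{W/\e}/\sqrt\e$ solves $\e\Delta k+\beta\cdot\nabla k-(\Delta W)k=0$. So the gradient estimate follows from \eqref{C1}.
\end{proof}

\subsection{The invariant density}
By (A1), the diffusion has a smooth invariant density $\rho>0$. Fix $m\in\M_0$ and put $q=\dv b+\Delta V_m$. The matrices $A=Db(m)$ and $P=\nabla^2V_m(m)$ satisfy $A^{\mathsf T}P+PA+2P^2=0$. This gives $q(m)=0$ and $P\,D\beta_m(m)+D\beta_m(m)^{\mathsf T}P=2P^2$.

Fix $v>0$ so small that $\{V_m\le5v\}$ is a convex neighborhood of $m$ on which $V_m$ is smooth and $-\beta_m$ strictly contracts the norm $(x\cdot Px)^{1/2}$. With $y_s$ the orbit of $\beta_m$ through $y_0=x$, the function
\[
\mathsf C(x)=\exp\Big\{-\int_{-\infty}^0q(y_s)\,ds\Big\}
\]
is smooth and solves $\beta_m\cdot\nabla\mathsf C+q\,\mathsf C=0$. The next result is a local version of the expansions in \cite{Sheu,Day,Mik}, valid with several attractors.

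\begin{prop}\label{p:rho}
Uniformly on $\{V_m\le v\}$, we have $\rho\sim\rho(m)\,\mathsf C\,e^{-V_m/\e}$ and $\e\nabla\log\rho\to-\nabla V_m$.
\end{prop}

\begin{proof}
Fix $a\in(0,1)$. Let $g'(s)=e^{(1-a)s/\e}\xi(s)$, where $\xi$ is smooth, non-increasing, equal to $1$ on $[0,3v]$ and to $0$ beyond $4v$. The function $g(V_m)$ is constant outside a compact set, and
\[
\Le g(V_m)\le-g'(V_m)\,\{a|\nabla V_m|^2-\e\Delta V_m\}.
\]
The bracket is at least $\e$ outside $\{V_m\le C_a\e\}$ and at least $-C\e$ inside. Integrating against $\rho$ gives
\[
\int_{\{V_m\le3v\}}e^{(1-a)V_m/\e}\rho\le C_a'\int_{\{V_m\le C_a\e\}}\rho .
\]
By Lemma \ref{l:grad}, $|\nabla\log\rho|\le C/\e$. Since $a$ is arbitrary, $k=\rho\,e^{V_m/\e}/(\rho(m)\mathsf C)$ is at most $e^{o(1)/\e}$ on $\{V_m\le2v\}$.

We have $k(m)=1$ and
\[
\e\Delta k+(-\beta_m+2\e\nabla\log\mathsf C)\cdot\nabla k+\e\,(\Delta\mathsf C/\mathsf C)\,k=0 .
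\]
Let $Y^x$ and $Y^m$ be the diffusions generated by the first two terms, started at $x$ and $m$ and driven by the same noise. Take $V_m(x)\le3v/2$ and $T=\e^{-1/2}$. Their generator applied to $e^{V_m/2\e}$ is bounded above by a constant. So, outside an event of probability $e^{-c/\e}$, both stay in $\{V_m<2v\}$ until time $T$.

When they do, contraction gives $|Y^x_T-Y^m_T|\le Ce^{-cT}$, and $k(Y^x_T)\sim k(Y^m_T)$ by Lemma \ref{l:grad}. The Feynman--Kac weights are $e^{O(\e T)}=1+o(1)$. The exceptional event contributes at most $e^{(o(1)-c)/\e}$. Optional stopping thus gives $k(x)=(1+o(1))k(m)+o(1)$. The gradient estimate follows from \eqref{C1}.
\end{proof}

\section{Proof of Theorem \ref{t:EK}}\label{s:EK}

\subsection{The rate as a flux}
For a smooth bounded domain $D$ with outer normal $\mathbf n$, Green's formula reads
\begin{equation}\label{green}
\int_D\rho\,\Le g=\int_{\partial D}\big\{\e\rho\,\partial_{\mathbf n}g-\e g\,\partial_{\mathbf n}\rho+\rho g\,b\cdot\mathbf n\big\}\,dS .
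\end{equation}
Take $D=\{V_m<v\}$ and $g=w$. By Lemmata \ref{l:grad}, \ref{l:basic} and Proposition \ref{p:rho}, the boundary term is at most $\rho(m)e^{-(v-o(1))/\e}$ in absolute value. So \eqref{hw} gives
\[
\int_{\B_m}\rho w\sim\int_D\rho\sim(2\pi\e)^{d/2}\nu(m)\rho(m).
\]
With \eqref{flat}, we obtain for every pair $m\neq m'$
\begin{equation}\label{flux}
r_\e(m,m')\sim\frac{\int_{\B_m}\rho\,h_{m'}}{(2\pi\e)^{d/2}\nu(m)\rho(m)},\qquad\int_{\B_m}\rho\,h_{m'}=\int_D\rho\,\Le h_{m'} .
\end{equation}

Now assume (S), and take $J=\{m'\}$. An instanton $\gamma$ is calibrated. Its momentum does not vanish identically, since no orbit leaves a sink. By \eqref{ham} it never vanishes, so $W$ is positive and strictly decreasing along $\gamma$. By (F1), $\gamma$ accumulates as $t\to\infty$ at an equilibrium $\sigma$, and $V_m(\sigma)+W(\sigma)=V(m,m')$. We have $\sigma\ne m$ by monotonicity, and $\sigma\ne m'$ because $W=0$ near $m'$. So $\sigma$ is a gate. Near it $\gamma$ is an orbit of $\beta$, and therefore $\gamma$ converges to $\sigma$.

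The minimum of $V_m+W$ on $\partial D$ is $V(m,m')$. It is attained exactly on the compact set $\mathcal A$ of points where instantons cross $\partial D$. Indeed, at a minimum point one can join the backward orbit of $\beta_m$ to a calibrated curve. Proposition \ref{p:h} applies near each point of $\mathcal A$, hence uniformly on a neighborhood $\mathcal N$ of $\mathcal A$ in $\partial D$.

Apply \eqref{green} with $g=h$. By Lemmata \ref{l:grad} and \ref{l:LD}, the integral over $\partial D\setminus\mathcal N$ is at most $\rho(m)e^{-(V(m,m')+c)/\e}$. On $\mathcal N$ the integrand is
\[
\rho h\,\{(b+\nabla V_m-\nabla W)\cdot\mathbf n+o(1)\}.
\]
On $\mathcal A$ we have $b+\nabla V_m-\nabla W=\dot\gamma$ and $\dot\gamma\cdot\mathbf n=|\nabla V_m|>0$. The integral concentrates on $\mathcal A$, and therefore
\begin{equation}\label{laplace}
r_\e(m,m')\sim\frac{\sqrt\e}{(2\pi\e)^{d/2}\nu(m)}\int_{\mathcal N}\mathsf C\,\mathsf K\,|\nabla V_m|\,e^{-(V_m+W)/\e}\,dS .
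\end{equation}

If $b$ is analytic, so are $\partial D$ and the phase. A Laplace integral with a non-negative analytic phase and a smooth non-negative amplitude, supported near a zero of the phase and positive at that zero, is equivalent to $c\,\e^\lambda|\log\e|^j$ with $c>0$, $\lambda\in\mathbb Q$ and $j\ge0$ an integer \cite[Chapter 7]{AGV}. A partition of unity then gives assertion (3).

\subsection{The prefactor}
Along an instanton put $P=\nabla^2V_m$, $Q=-\nabla^2W$ and $S=P-Q$. The function $V_m+W$ is minimal on $\gamma$, so $S\ge0$ and $S\dot\gamma=0$. Let $\det'S$ be the product of the $d-1$ largest eigenvalues of $S$, and let $e=\dot\gamma/|\dot\gamma|$. The adjugate of $S$ is $(\det'S)\,e\otimes e$.

Differentiating $\mathsf H(x,\nabla V_m)=\mathsf H(x,-\nabla W)=0$ twice and subtracting gives
\[
\dot S=-(Db+2P)^{\mathsf T}S-S(Db+2Q).
\]
Let $X$ and $Y$ be the fundamental matrices of $Db+2P$ and $Db+2Q$. Then $X^{\mathsf T}SY$ is constant, so the rank of $S$ is constant. Both $X$ and $Y$ carry $\dot\gamma(0)$ to $\dot\gamma(t)$. Taking adjugates, we find that $\det'S\,\det X\det Y/|\dot\gamma|^2$ is constant. Moreover $\frac d{dt}\log(\det X\det Y)=2q-2\Delta W$. Extend $\mathsf C$ along $\gamma$ by its integral formula. By \eqref{K}, for a non-degenerate instanton the number
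\begin{equation}\label{kap2}
\kappa(\gamma)=\frac{\mathsf C\,\mathsf K\,|\dot\gamma|}{\nu(m)\sqrt{2\pi\det'S}}\in(0,\infty)
\end{equation}
does not depend on the point of $\gamma$ where it is computed.

If all instantons are non-degenerate, the points of $\mathcal A$ are isolated, hence finite in number. At each of them the Hessian of the phase on $\partial D$ has determinant $(e\cdot\mathbf n)^2\det'S$. Laplace's method in \eqref{laplace} gives $r_\e(m,m')\sim e^{-V(m,m')/\e}\sum_\gamma\kappa(\gamma)$.

It remains to compute \eqref{kap2}. We have $\nabla^2V_m+\varphi\nabla^2\varphi=S-\nabla\varphi\otimes\nabla\varphi$, with $S$ singular, and $\dot\gamma\cdot\nabla\varphi=-\varphi|\nabla\varphi|^2$. Hence
\[
\big|\det(\nabla^2V_m+\varphi\nabla^2\varphi)\big|=(e\cdot\nabla\varphi)^2\,{\det}'S=\frac{\varphi^2|\nabla\varphi|^4}{|\dot\gamma|^2}\,{\det}'S .
\]
Insert this in \eqref{kap2} and let $t\to\infty$. By \eqref{eik} and \eqref{K} we obtain \eqref{kappa}. Under the hypothesis of (2), the left-hand side of the last display tends to $|\det\mathbb H|\ne0$, because $\varphi\nabla^2\varphi\to0$. So $\det'S>0$, and (2) follows. \qed

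\subsection{Proof of Corollary \ref{c:full}}
By Lemma \ref{l:LD}, forests with $k$ arrows and cost above $\mathcal V_k$ are negligible compared with $Z_k$. The others contain only essential arrows. By Theorem \ref{t:EK} their weights have the form $(c+o(1))\,\e^{-a}|\log\e|^je^{-\mathcal V_k/\e}$ with $c>0$. Hence $\Pi_k$ and $\vartheta_k/\vartheta_{k+1}$ converge. In the non-degenerate case $a=j=0$, so $\vartheta_k\sim c_k\,e^{(\mathcal V_k-\mathcal V_{k-1})/\e}$. The constants $c_k$ can be absorbed in the semigroups.

Let $n=2$, and let $T(x)$ be the mean time of the first mark of type $m'$. Then
\[
T(x)=w(x)+\EE_x[T(x_\e(\zeta));\text{type }m].
\]
Taking suprema and infima over $\B_m$ and using \eqref{flat}, we get $T\sim1/r_\e(m,m')$ on $\B_m$. By Lemma \ref{l:basic}, $T=o(1/r_\e(m,m'))$ on $\E(m')$. The last claim follows from the strong Markov property. \qed

\section{Proof of Theorem \ref{t:pot}}\label{s:proofpot}

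\subsection{Level sets and forests}
Condition (A1) holds with $\Phi=(U-\min U)/2$. The function $U$ decreases strictly along non-constant orbits of $b$ and $b^*$. At a critical point, $A=Db$ and $\mathbb H=\nabla^2U$ satisfy $\mathbb HA+A^{\mathsf T}\mathbb H=-2\mathbb H^2$. So the point is hyperbolic, and its unstable dimension is its index. This gives (A3). At a saddle $\sigma$ of index one, the two unstable orbits enter the two local components of $\{U<U(\sigma)\}$. The same holds for $b^*$.

From $\frac14|\dot\phi-b|^2=\frac14|\dot\phi+b^*|^2+\frac d{dt}U(\phi)$ we get, with $V^*$ the quasi-potential of $b^*$,
\begin{equation}\label{rev}
V(x,y)=V^*(y,x)+U(y)-U(x).
\end{equation}
In particular $E(m,m'):=V(m,m')+U(m)\ge\Theta(m,m')$. Also $V_m=U-U(m)$ on the basin of $m$ for $b^*$.

For $H\in\R$, call two minima $H$-equivalent if they are equal or $\Theta\le H$. A \emph{well} is an $H$-class for some $H$. The wells form a tree under inclusion. For a well $A\ne\M_0$, let $H_A=\Theta(A,\M_0\setminus A)$. Let $\W_A$ be the component of $\{U<H_A\}$ whose minima are the points of $A$.

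Sibling wells have the same $H_A$. Call them \emph{adjacent} if the closures of their components meet. They then meet at saddles of index one, and the adjacency graph of a family of siblings is connected \cite[Appendix B]{LLS2}. By \eqref{rev}, adjacent wells $A,A'$ contain points $m,m'$ with $E(m,m')=H_A$. To find them, descend from a common saddle at no cost, for $b^*$ into $\W_A$ and for $b$ into $\W_{A'}$.

We also use the following fact.
\begin{itemize}
\item[(F3)] If $z\in\partial\W_A$ and $V(z,m')=0$ for some $m'\in\M_0\setminus A$, then $z$ is a saddle of index one joining $\W_A$ to another component of $\{U<H_A\}$.
\end{itemize}
Otherwise $\{U<H_A\}$ is contained in $\W_A$ near $z$. Paths from $z$ with vanishing action then enter $\W_A$, by (F2) if $z$ is critical, and they cannot leave it.

Call a forest \emph{tight} if exactly one arrow leaves each well containing no root, and no arrow leaves a well containing a root.

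\begin{lem}\label{l:tight}
Among the forests with a given set of roots, the cheapest are exactly the tight ones with $E=\Theta$ on all arrows. Their cost depends only on $U$.
\end{lem}

\begin{proof}
Up to a term depending only on $U$ and the roots, the cost is $\sum_eE(e)$, the sum running over the arrows. For each $H$,
\[
\#\{e:E(e)>H\}\ge\#\{e:\Theta(e)>H\}\ge\#\{\text{$H$-classes containing no root}\}.
\]
Equality holds for all $H$ exactly for the forests described. Integrating in $H$, it remains to show that one exists.

Start from $\M_0$. Orient the children that contain no root along the adjacency graph, towards those that contain one. Realize each link by an arrow with $E=\Theta$. Repeat inside each child, using as root the tail of its outgoing arrow if it has one.
\end{proof}

So the $\mathcal V_k$ depend only on $U$, and essential pairs satisfy $E=\Theta$.

\subsection{Proof of assertion (2)}
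Let $(m,m')$ be essential, and let $A$ be the largest well containing $m$ but not $m'$. Then $V(m,m')=H_A-U(m)$. Let $\sigma\ne m,m'$ be an equilibrium with $V(m,\sigma)+V(\sigma,m')=V(m,m')$.

Almost optimal paths through $\sigma$ cross $\partial\W_A$. By \eqref{rev}, a limit $z$ of the crossing points satisfies $V^*(z,m)=V(z,m')=0$. According as $\sigma$ is visited after or before the crossing, we have
\[
V(z,\sigma)=V(\sigma,m')=0\qquad\text{or}\qquad V^*(z,\sigma)=V^*(\sigma,m)=0 .
\]
By (F3), $z$ is a saddle of index one. By (F2) and (iii), $\sigma$ is $z$ or a sink. If it were a sink, the last display would force $\sigma\in\{m,m'\}$. So $\sigma=z$. One orbit of $b$ from $\sigma$ ends at $m'$, and the other ends in $A$. This proves (S).

By \eqref{rev}, the instantons are the reversed orbits $\gamma_\sigma$ of the statement. Near them $V_m=U-U(m)$, so $q=-\dv\ell$. Theorem \ref{t:EK}-(2) applies with $\mathbb H=\nabla^2U(\sigma)$. \qed

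\subsection{Proof of assertion (1)}
Now $\rho$ is proportional to $e^{-U/\e}$. Put $\pi(m)=\nu(m)e^{-U(m)/\e}$. For a well $A\neq\M_0$ and a non-empty set $J\subset\M_0\setminus A$, put
\[
c_\e(A,J)=\sum_{m\in A,\ m'\in J}\pi(m)\,r_\e(m,m').
\]
Suppose that $J$ is a sibling of $A$, or that (iii) holds and $J$ is a single point. We claim that
\begin{equation}\label{cap}
e^{H_A/\e}\,c_\e(A,J)\to\sum_\sigma\omega(\sigma),
\end{equation}
the sum being over the points $\sigma\in\partial\W_A$ with $W(\sigma)=0$. By (F3) these are saddles of index one, and in both cases they are gates to $J$.

Let $D=\W_A\cap\{U<H_A-v\}$, where $v$ is so small that $[H_A-v,H_A)$ contains no critical value. By \eqref{flux},
\[
c_\e(A,J)\sim(2\pi\e)^{-d/2}\int_De^{-U/\e}\Le h .
\]
On $\W_A$ we have $U+W\ge H_A$. If equality holds at $x\in\partial D$, then by \eqref{rev} and (F3) a calibrated curve from $x$ is a reversed orbit of $b^*$ converging to one of these gates. Conversely, each gate has exactly one such orbit in $\W_A$, and $U+W=H_A$ along it.

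The computation of Section \ref{s:EK} now applies to \eqref{green} on this domain, with $U$ in place of $V_m$ and $\mathsf C=1$. Since $\nabla^2U(\sigma)$ is invertible, each gate contributes $(1+o(1))\,\omega(\sigma)e^{-H_A/\e}$. The rest of the boundary is exponentially negligible. This proves \eqref{cap}. For siblings, the limit is symmetric in the two wells, and positive exactly when they are adjacent.

Let $t(A,m)$ be the total weight of the tight trees on a well $A$ with root $m$. We claim that $t(A,m)\sim z(A)\pi(m)$, where $z(A)=ce^{c'/\e}$ for some $c>0$ and $c'\in\R$ independent of $m$. This is clear for singletons. In general, such a tree consists of a tight tree on each child of $A$ and of arrows forming a tree on the set of children. By induction,
\[
t(A,m)\sim\pi(m)\prod_{A'}z(A')\sum_{\text{trees}}\ \prod_{A'\to A''}c_\e(A',A''),
\]
where the trees on the children are rooted at the child containing $m$. By \eqref{cap}, symmetry and connectedness, the last sum is equivalent to a positive constant times an exponential, both independent of the root. This proves the claim.

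By Lemmata \ref{l:LD} and \ref{l:tight}, only tight forests with optimal root sets matter in $Z_k$. Such a forest consists, for each maximal well $A$ without roots, of a tight tree on $A$ and an arrow from its root to a point $m_A$ in a sibling of $A$. For fixed roots and fixed points $(m_A)$, the total weight is equivalent to
\[
\prod_Az(A)\,c_\e(A,\{m_A\}).
\]
The root reached from each vertex depends only on $(m_A)$. The absence of cycles depends only on which siblings contain the $m_A$.

Summing over $(m_A)$ and using \eqref{cap} for siblings gives $Z_k\sim c_ke^{-\mathcal V_k/\e}$ with $c_k>0$. This identifies the time scales. Under (iii), \eqref{cap} also holds for single points, so every $\Pi_k$ converges. \qed

\section{Proof of Theorem \ref{t:cex}}\label{s:cex}

\subsection{The drift}
Write the points of $\R^3$ as $(x,y)$, with $y=y_1+iy_2\in\mathbb C$. Choose an even $\psi\in C_c^\infty(\R)$ such that $g(s)=s^2/2+\psi(s)$ equals $g(0)-s^2/2$ on $[-1,1]$ and has only the critical points $0,\pm2$, all non-degenerate. Put $D_1=g(0)-g(2)$.

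Let $\xi_1,\xi_2,\xi_3$ be smooth functions increasing from $0$ to $1$. The first two vary only in $[1,2]$, with $\xi_1\ge\xi_2$ and $\xi_1\not\equiv\xi_2$. The third varies only in $[2,3]$. Let $f$ be smooth and quadratic at infinity, with non-degenerate minima at $-1$ and $4$, a non-degenerate maximum at $0$, and no other critical point. We require
\[
D_0:=f(0)-f(-1)<D_1<f(3)-f(4),\qquad f'<-\|\psi\|_\infty\|\xi_1'+\xi_2'\|_\infty\ \text{ on }[1,2].
\]
Let $\xi$ be a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For a small $\alpha>0$, set
\[
U=f(x)+\tfrac12|y|^2+\xi_1(x)\psi(y_1)+\xi_2(x)\psi(y_2),\qquad\ell=-\alpha\,\xi_3(x)\,\xi(|y|)\,(0,iy).
\]
On the support of $\ell$ the function $U$ is radial in $y$. Hence $\ell\cdot\nabla U=0$, and clearly $\dv\ell=0$. The critical points of $U$ are $m=(-1,0)$, the origin, and the nine points with $x=4$ and $y_1,y_2\in\{0,\pm2\}$. All are non-degenerate, and the growth conditions hold.

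The minima are $m$, of depth $D_0$, and the four points $(4,\pm2\pm2i)$, of depth $D_1$. Hypothesis (iii) fails only at the origin, one of whose orbits ends at the point $(4,0)$ of index two. Fix $D\in(D_0,D_1)$, and let $u_0$ be equal to the sign of $y_1y_2$ at the four deep minima.

\subsection{The exit angle}
Start from $m$, and let $\tau$ be the hitting time of $\{x=1\}$. Until $\tau$ the coordinates $x$ and $y$ are independent, and $y$ is an Ornstein--Uhlenbeck process. In probability $1\prec\tau\prec e^{D/\e}$. So $y(\tau)/\sqrt\e$ converges in law to a standard Gaussian vector.

During a bounded time after $\tau$, the process follows the orbit $(x(t),0)$, and $y/\sqrt\e$ converges in law to the solution $Y$ of the linearized equation \cite[Chapter 2]{FW}. While $x(t)\le2$, this equation is
\[
dY_k=(2\xi_k(x(t))-1)Y_k\,dt+\sqrt2\,dB_k,\qquad k=1,2 .
\]
So when $x(t)=2$, the components are independent and $Y_1$ has the larger variance. Afterwards $dY=(1+i\alpha\xi_3(x(t)))Y\,dt+\sqrt2\,dB$.

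Once the orbit has passed $x=3$, the process stays in $\{x>3\}$ until time $e^{D/\e}$ with probability tending to one. There, as long as $|y|\le\frac12$, it solves exactly $dy=(1+i\alpha)y\,dt+\sqrt{2\e}\,dB$. With a suitable origin of time, variation of constants gives
\[
y(t)=\sqrt\e\,e^{i\theta_0}e^{(1+i\alpha)t}\,(\mathsf Z_\e+o(1))\qquad\text{for large }t.
\]
Here $\theta_0$ is a constant and $\mathsf Z_\e$ converges in law to a centered Gaussian vector $\mathsf Z$. By rotation invariance of the noise, the law of $\mathsf Z$ does not depend on $\alpha$. Its components are independent, and $\operatorname{Var}\mathsf Z_1>\operatorname{Var}\mathsf Z_2>0$.

The circle $|y|=\frac12$ is reached at time $-\log(2\sqrt\e|\mathsf Z_\e|)+o(1)$. From there the process follows the flow, which turns by a fixed angle before reaching $|y|=1$. The angle on that circle is therefore
\[
\arg\mathsf Z_\e-\alpha\log|\mathsf Z_\e|+\tfrac\alpha2\log(1/\e)+\theta_1+o(1),
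\]
with $\theta_1$ constant. The region $|y|\ge1$ is forward invariant. In it the flow is a product of two gradient flows, and it leads each open quadrant to its minimum. Since $D<D_1$, the process is still close to that minimum at time $e^{D/\e}$, with probability tending to one. As $\mathsf Z$ has a density, we conclude that
\[
u_\e(e^{D/\e},m)=F_\alpha\big(\tfrac\alpha2\log(1/\e)+\theta_1\big)+o(1),\qquad F_\alpha(s)=\EE\big[\operatorname{sgn}\sin2(\arg\mathsf Z-\alpha\log|\mathsf Z|+s)\big].
\]
The function $F_\alpha$ is continuous, and $F_\alpha(s+\pi/2)=-F_\alpha(s)$. Finally,
\[
F_0(\pi/4)=\PP[|\mathsf Z_1|>|\mathsf Z_2|]-\PP[|\mathsf Z_1|<|\mathsf Z_2|]>0 .
\]
By dominated convergence, $F_\alpha(\pi/4)>0$ for small $\alpha>0$. So $F_\alpha$ is periodic and not constant. \qed

\end{document}
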